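\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[all]{xy}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\MT}{\mathit{MT}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
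\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mthmG}{Main Theorem (with group actions)}
\newtheorem*{mthmT}{Main Theorem (for topological manifolds)}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[Cobordism categories of local geometries]{The homotopy type of the cobordism category of a local geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the homotopy type of the cobordism category of any class of spaces that can be glued along open subsets, can be cut along objects, and whose families are trivial near compact sets. This extends the theorem of Galatius, Madsen, Tillmann and Weiss to manifolds with a proper action of an arbitrary Lie group, and to topological manifolds with tangential structure in every dimension, including four. We also show that the fixed point formula of Galatius and Sz\H{u}cs for finite groups fails for every compact Lie group of positive dimension.
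\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

Fix an integer $d\ge0$ and a Lie group $G$. The equivariant cobordism category $\cC_d^G$ is built from smooth manifolds on which $G$ acts properly with compact orbit space. Its objects have dimension $d-1$ and no boundary, and its morphisms are $d$-dimensional cobordisms. The category $\cC_d^{\Top}$ is built in the same way from compact topological manifolds, with no action. The spaces of morphisms are
\[
\cC_d^G(M_0,M_1)\simeq\coprod_W B\Diff^G(W;\partial W),\qquad
\cC_d^{\Top}(M_0,M_1)\simeq\coprod_W B\Homeo(W;\partial W),
\]
with one $W$ from each isomorphism class of cobordisms.

For trivial $G$, Galatius, Madsen, Tillmann and Weiss \cite{GMTW} proved that
\begin{equation}\label{eq:gmtw}
B\cC_d\simeq\Omega^{\infty-1}\MT O(d),
\end{equation}
where $\MT O(d)$ is the Thom spectrum of the negative of the universal bundle over $BO(d)$. Galatius and Sz\H{u}cs \cite{GS} extended this to \emph{finite} groups $G$. Gomez Lopez and Kupers \cite{GLK} extended it to topological manifolds of dimension $d\ne4$. We remove both restrictions, by proving one theorem in which tangent bundles do not appear.

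For a locally compact space $W$, let $\Gamma_c(W)$ be the spectrum defined by the spaces $\Map_*(W^+,S^k)$, where $W^+$ is the one-point compactification. It is covariant for open embeddings. By a \emph{geometry} $\cF$ we mean a notion of family of locally compact spaces with structure, subject to two axioms: structures glue along open subsets, and every family is a product near each compact subset of a fiber (Definition~\ref{def:geometry}). Let $\cM$ be the $\infty$-category of the fibers, compact or not, and their open embeddings. We put
\begin{equation}\label{eq:MT}
\MT(\cF)=\hocolim_{W\in\cM}\Gamma_c(W).
\end{equation}
To form a cobordism category $\cC_\cO$ one must also choose a system of objects $\cO$, for instance the collared closed hypersurfaces. We call it \emph{ample} if every proper real function on a fiber can be perturbed to have an object as its zero set (Definition~\ref{def:ample}). Every geometry has an ample system.

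\begin{mthm}
For every geometry $\cF$ and every ample system of objects $\cO$ there is a natural weak equivalence
\[
B\cC_\cO\simeq\Omega^{\infty-1}\MT(\cF).
\]
\end{mthm}

For smooth $d$-manifolds the colimit \eqref{eq:MT} can be taken over the single object $\R^d$. Since $\Gamma_c(\R^d)=S^{-d}$, this gives \eqref{eq:gmtw}.

For $G$-manifolds the part of $\R^d$ is played by the tubes $G\times_HV$. Here $H\le G$ is compact, $V$ is an orthogonal representation of $H$, and $\dim G/H+\dim V=d$. Write $\lambda=(H,V)$ for the isomorphism class of the tube. The Lie group $A_\lambda=N_{G\times O(V)}(H)/H$ of its linear isometries acts on $V^H$.

\begin{mthmG}
For every Lie group $G$ and every $d$,
\[
B\cC_d^G\simeq\Omega^{\infty-1}\MT^G(d),\qquad \MT^G(d)=\hocolim_{G\times_HV}\Gamma_c(V/H),
\]
where the colimit is over the $\infty$-category of tubes and equivariant embeddings. There is a finite filtration $0=F_{d+1}\to F_d\to\dots\to F_0=\MT^G(d)$ whose quotients are sums of Thom spectra,
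\[
F_j/F_{j+1}\simeq\bigvee_{\lambda=(H,V),\ \dim V^H=j}(BA_\lambda)^{-V^H}.
\]
\end{mthmG}

We prove this with arbitrary equivariant tangential structure. On components it identifies the bordism group of cocompact proper $G$-manifolds of dimension $d-1$ with $\pi_{-1}\MT^G(d)$. The filtration is a spectrum level form of the orbit type filtration that goes back to Conner and Floyd \cite{CF}.

For finite $G$, the answer in \cite{GS} is the fixed point space $(\Omega^{\infty-1}\MT O_d)^G$ of a genuine $G$-spectrum. That spectrum is defined for every compact Lie group, but it gives the right answer for no other.

\begin{theorem}\label{thm:failure}
Let $G$ be a compact Lie group of positive dimension. For every $d\ge0$, the Pontrjagin--Thom map $B\cC_d^G\to(\Omega^{\infty-1}\MT O_d)^G$ fails to be surjective on rational homotopy groups.
\end{theorem}

For $d=0$ this reflects a known difficulty in equivariant loop space theory, cf.\ \cite{CW}.

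In the topological case a tangential structure is a map $\theta\colon B\to B\Top(d)$. Let $\MT(\theta)$ be the Thom spectrum of the negative of the $\R^d$-bundle that it classifies.

\begin{mthmT}
For every $d\ge0$ and every $\theta$, there is a weak equivalence $B\cC^{\Top}_\theta\simeq\Omega^{\infty-1}\MT(\theta)$. If $\theta$ is lifted to $BO(d)$, then forgetting smooth structures gives a weak equivalence $B\cC_\theta\to B\cC_\theta^{\Top}$.
\end{mthmT}

For $d\neq4$ this is due to \cite{GLK}, whose proof uses smoothing theory. Gomez Lopez \cite{GL} proved the piecewise linear analogue of \eqref{eq:gmtw}, and discusses how to adapt his scanning argument to topological manifolds. We therefore claim no priority for $d=4$ in the absence of tangential structure.

Other extensions of \eqref{eq:gmtw} treat smooth manifolds with geometric structures \cite{Ayala,GP}, with corners \cite{Genauer}, or with Baas--Sullivan singularities \cite{Perlmutter}. Our proof borrows several ideas. Sheaves of manifolds with a proper real function come from \cite{MW,GMTW}, delooping one direction at a time from \cite{GRW10}, and the use of a discrete set of objects from \cite{GRW14}. Lemma~\ref{lem:turn} is a version of Gromov's flexibility argument \cite{Gromov}, which was applied to cobordism categories in \cite{Ayala,RW,GLK}; see also \cite{Dotto}. The reduction of \eqref{eq:MT} to local models follows the pattern of factorization homology \cite{AF}, and Proposition~\ref{prop:rho} is modelled on Voevodsky's description of framed correspondences \cite{GaPa}. We do not treat topological manifolds with a group action, or manifolds embedded in finite codimension.

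\section{The cobordism category and its sheaves}

Limits, colimits, fibers and sheaf conditions for spaces are always meant in the homotopical sense. We write $\|A_\bullet\|$ for the realization of a semi-simplicial space. Locally compact spaces are assumed Hausdorff and second countable.

\subsection{Recollection on presheaves}

Let $\cX$ be the category of smooth manifolds without boundary. A presheaf of spaces $P$ on $\cX$ has the representing space $|P|=\colim_{[n]}P(\Delta^n_e)$, where $\Delta_e^n\cong\R^n$ is the extended simplex. We call $P\to P'$ a \emph{weak equivalence} if $|P|\to|P'|$ is an equivalence. A \emph{concordance} is a natural map $P(X)\to P'(X\times\R)$; its ends are the restrictions to $X\times\{0\}$ and $X\times\{1\}$. The \emph{stalk} of $P$ at $x\in X$ is $P_x=\colim_{U\ni x}P(U)$.

\begin{lemma}\label{lem:presheaf}
\begin{enumerate}[(i)]
\item The functor $P\mapsto|P|$ preserves colimits and finite products.
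\item The ends of a concordance induce homotopic maps.
\item A map which is an equivalence on all stalks is a weak equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds for the realization of simplicial spaces. The presheaf represented by $X$ realizes to the homotopy type of $X$. Taking $X=\R$ gives (ii). It also follows that the right adjoint of $|-|$ sends $Y$ to $X\mapsto\Map(X,Y)$. This presheaf satisfies descent for hypercovers \cite{DI}, which gives (iii).
\end{proof}

We also need the following form of a result of Segal \cite[Proposition~1.6]{Segal}; see \cite{ERW} for the semi-simplicial version.

\begin{lemma}\label{lem:segal}
Let $u\colon A_\bullet\to A'_\bullet$ be a map of semi-simplicial spaces such that all face maps induce equivalences between the fibers of $u$. Then the fiber of $u_0$ over a vertex maps by an equivalence to the fiber of $\|u\|$.
\end{lemma}

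\subsection{Geometries}

Let $\cE$ be the following category. An object, written $Q/X$, is a continuous map $\pi\colon Q\to X$ with $Q$ locally compact and $X\in\cX$. A morphism $Q'/X'\to Q/X$ is a commutative square in which $X'\to X$ is smooth and $Q'\to X'\times_XQ$ is a local homeomorphism.

Given a functor $\cF$ from $\cE^{\mathrm{op}}$ to spaces, a \emph{family} over $X$ is a pair $(Q,\sigma)$ with $\sigma\in\cF(Q/X)$. We often omit $\sigma$. An \emph{embedding} of families over $X$ is an open embedding $e\colon Q\to Q'$ over $X$ together with a path from $\sigma$ to $e^*\sigma'$. A family $W$ over a point pulls back to the \emph{constant family} $X\times W$.

\begin{definition}\label{def:geometry}
The functor $\cF$ is a \emph{geometry} if it satisfies the following.
\begin{enumerate}[(G1)]
\item For each $Q/X$, the restriction of $\cF$ to the open subsets of $Q$ is a sheaf.
\item Let $Q$ be a family over $X$, let $x\in X$, and let $K\subseteq Q_x$ be compact. Then there are open neighborhoods $U\subseteq X$ of $x$ and $V\subseteq Q_x$ of $K$, and an embedding of families $U\times V\to Q|U$ which is the inclusion on $\{x\}\times V$.
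\end{enumerate}
\end{definition}

Fix a geometry. Choose one family over a point in each equivalence class. Let $\cM(X)$ be the $\infty$-category with these objects, in which the morphisms from $W$ to $W'$ are the embeddings of families $X\times W\to X\times W'$. These form a presheaf $\Emb(W,W')$. Let $\cM$ be the $\infty$-category with the same objects and with mapping spaces $|\Emb(W,W')|$. By (G1) the empty space is an initial object of $\cM$.

For $O/X\in\cE$, let $\cD(O/X)$ be the space of families $Q$ over $X$ equipped with a proper map $Q\to O$ over $X$. For a locally compact space $N$, define a presheaf by
\[
D(N)(X)=\cD(X\times N/X).
\]
Its elements are pairs $(Q,f)$, with $f\colon Q\to N$ continuous and $(\pi,f)$ proper. We shall use four operations.

\begin{enumerate}[(D1)]
\item \emph{Pullback.} $\cD$ is a functor on $\cE^{\mathrm{op}}$. Thus a local homeomorphism $N'\to N$ induces $D(N)\to D(N')$. A homotopy $e_t$ for which $(t,n)\mapsto(t,e_t(n))$ is a local homeomorphism induces a concordance.
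\item \emph{Gluing.} For open $O_1,O_2\subseteq O$ we have $\cD(O_1\cup O_2)\simeq\cD(O_1)\times_{\cD(O_1\cap O_2)}\cD(O_2)$. Indeed proper maps can be glued, and so can structures, by (G1).
\item \emph{Change of target.} A based map $\phi\colon N^+\to N'^+$ induces $D(N)\to D(N')$, sending $(Q,f)$ to $((\phi f)^{-1}(N'),\phi f)$. A based homotopy induces a concordance.
\item \emph{Shrinking.} Let $N'\subseteq N$ be open and $S\subseteq N'$ finite. Suppose there is an isotopy of open embeddings $e_t\colon N\to N$, fixed near $S$, with $e_0=\mathrm{id}$, $e_t(N')\subseteq N'$ and $e_1(N)\subseteq N'$. By (D1), restriction $D(N)\to D(N')$ is then invertible up to concordances that do not change germs at $S$. So it is a weak equivalence, and remains one after base change along any map to the presheaf of germs at $S$.
\end{enumerate}

Write $I_\epsilon^k=(-\epsilon,\epsilon)^k$. The presheaf of germs at the origin of $\R^k$ is
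\[
D_k^\circ=\colim_{\epsilon\to0}D(I^k_\epsilon).
\]
A germ at another point, or along the graph of a continuous map $X\to\R^k$, is regarded as an element of $D^\circ_k$ by translation.

\subsection{The cobordism category}

\begin{definition}\label{def:ample}
A \emph{system of objects} in $n$ variables is a presheaf $\cO$ with a map $\cO\to D_n^\circ$. It is \emph{ample} if for every $(W,f)\in D(\R^n)(\pt)$ there is a map $g\colon W\to\R^n$, equal to $f$ outside a compact set, such that the germ of $(W,g)$ at $0$ lifts to $\cO(\pt)$.
\end{definition}

For example, choose one point in each component of $D_n^\circ(\pt)$. The constant presheaf on the resulting set is ample. We call it the \emph{discrete system}.

Let $\cO$ be a system of objects in one variable. A sequence of continuous functions $a_0,\dots,a_p\colon X\to\R$ is \emph{admissible} if $a_i-a_{i-1}\ge1$ for all $i$. An element of $N_p\cC_\cO(X)$ consists of an admissible sequence, an element of
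\[
\colim_{\epsilon\to0}\ \cD\big(\{(x,t)\mid a_0(x)-\epsilon<t<a_p(x)+\epsilon\}/X\big),
\]
and lifts to $\cO(X)$ of its germs at $a_0,\dots,a_p$. By (D2) this is the nerve of a non-unital category in presheaves. We define $B\cC_\cO=\|\,|N_\bullet\cC_\cO|\,\|$. Proposition~\ref{prop:examples} compares this with the usual definitions.

\section{The spectrum $\MT(\cF)$ and its sheaves}

\subsection{The spectrum}

Maps $W^+\to S^k$ extend by the base point along open embeddings, also in families. Hence $\Gamma_c$ is a functor on $\cM$, and \eqref{eq:MT} is defined.

\begin{lemma}\label{lem:gammac}
For $V\subseteq W$ open, there is a natural cofiber sequence $\Gamma_c(V)\to\Gamma_c(W)\to\Gamma_c(W-V)$. On the open subsets of $W$, the functor $\Gamma_c$ is a cosheaf.
\end{lemma}

\begin{proof}
By Borsuk's homotopy extension theorem, the restriction $\Map_*(W^+,S^k)\to\Map_*((W-V)^+,S^k)$ is a Serre fibration. Its fiber is $\Map_*(V^+,S^k)$. This gives the first claim, and with it Mayer--Vietoris squares. After composing with a self-map of $S^k$ that collapses a disk about the base point, any compact family of maps $V^+\to S^k$ is supported in a compact subset of $V$. So $\Gamma_c$ also preserves directed unions.
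\end{proof}

For locally compact $N$, put
\[
T(N)=\colim_{W\in\cM}\Map_*(W^+,N^+).
\]
Based and unbased colimits agree here, because $\cM$ has an initial object. Passing from a prespectrum to its spectrum preserves colimits. Therefore the spaces $T(\R^k)$ form a prespectrum which presents $\MT(\cF)$.

\subsection{A sheaf model}

Let $P_W(N)(X)$ be the set of continuous maps $g\colon X\times W^+\to N^+$ that send $X\times\{\infty\}$ to $\infty$. Such a map determines the element $(g^{-1}(N),g)$ of $D(N)(X)$. This element is unchanged when $g$ is extended along a morphism of $\cM(X)$. We obtain a map of presheaves
\begin{equation}\label{eq:rho}
\colim_{W\in\cM(X)}P_W(N)(X)\longrightarrow D(N)(X).
\end{equation}
The colimit is a bar construction, so by Lemma~\ref{lem:presheaf}(i) the representing space of the source is $T(N)$. Thus \eqref{eq:rho} induces $\rho\colon T(N)\to|D(N)|$, naturally for based maps of $N^+$.

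\begin{proposition}\label{prop:rho}
The map $\rho\colon T(\R^k)\to|D(\R^k)|$ is an equivalence for all $k$.
\end{proposition}

\begin{proof}
The collapse maps $(\R^k)^+\to(I_\epsilon^k)^+$ are homotopy equivalences. By (D3) we may therefore put $N=I^k_\epsilon$ in \eqref{eq:rho} and pass to the colimit as $\epsilon\to0$. We show that the resulting map is an equivalence on the stalk at any $x\in X$.

Let $s\in(D_k^\circ)_x$ be represented by $(Q,f)$, and let $K=(\pi,f)^{-1}(x,0)$. This set is compact. By properness, the sets $Q_{U,\epsilon}=(\pi,f)^{-1}(U\times I_\epsilon^k)$ form a neighborhood basis of $K$ in $Q$.

Fix $W$. The fiber of $P_W(I^k_\epsilon)(U)\to D(I^k_\epsilon)(U)$ over $(Q_{U,\epsilon},f)$ is the space of embeddings of families $e\colon Q_{U,\epsilon}\to U\times W$. Indeed $e$ determines $g$, which must be $fe^{-1}$ on the image of $e$ and $\infty$ elsewhere. This $g$ is continuous because $(\pi,f)$ is proper. In the colimit over $U$ and $\epsilon$, the fiber over $s$ thus becomes the space of germs along $K$ of embeddings of $Q$ in $X\times W$.

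By (G2), $K$ has a product neighborhood $U\times V$. Let $V_1\supseteq V_2\supseteq\cdots$ be a basis of open neighborhoods of $K$ in $V$. Products of the $V_i$ with neighborhoods of $x$ form another neighborhood basis of $K$ in $Q$. So the fiber over $s$ is
\[
\colim_i\Emb(V_i,W)_x,
\]
naturally in $W$. Each term is a corepresentable functor on the stalk $\cM_x$, and therefore has contractible colimit over $W\in\cM_x$. Colimits of spaces commute with taking fibers over a fixed base. Hence the fiber of our map over $s$ is contractible.
\end{proof}

\section{Proof of the main theorem}

The proof consists of the equivalences
\[
B\cC_\cO\simeq|D(\R)|\simeq T(\R)\simeq\Omega^{\infty-1}\MT(\cF).
\]
The middle one is Proposition~\ref{prop:rho}. The other two both come from the cutting argument below, applied to two different systems of objects.

\subsection{Cutting}

Fix $k\ge0$, an ample system $\cO$ in $k+1$ variables, and an interval $J$ with $\R\subseteq J\subseteq[-\infty,\infty]$. An element of $Y_p(J)(X)$ consists of an element of $D(\R^k\times J)(X)$, an admissible sequence $a_0,\dots,a_p$, and lifts to $\cO(X)$ of the germs at the points $(0,a_i)$. This defines a semi-simplicial presheaf $Y_\bullet(J)$.

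\begin{proposition}\label{prop:cut}
The forgetful map $\|Y_\bullet(J)\|\to D(\R^k\times J)$ is a weak equivalence.
\end{proposition}

\begin{proof}
Let $s=(Q,f)\in D(\R^k\times J)(X)$. For a continuous function $a\colon X\to\R$, put
\[
O_a=\{(x,u,t)\in X\times\R^k\times\R\mid |t-a(x)|<\tfrac12\},\qquad Q_a=(\pi,f)^{-1}(O_a).
\]
A \emph{cut} of $s$ is a triple $(a,g,o)$ of the following kind. The map $(\pi,g)\colon Q_a\to O_a$ is continuous, and $g=f$ outside a closed subset of $Q_a$ which is proper over $X$. It follows that $(\pi,g)$ is proper. The element $o\in\cO(X)$ is a lift of the germ of $(Q_a,g)$ at $(0,a)$.

Let $Z_p$ be the presheaf of elements $s$ with $p+1$ cuts whose positions are admissible. It contains $Y_p(J)$, as the part where $g_i=f$ for all $i$. The sets $Q_{a_i}$ are disjoint. For $\tau\in[0,1]$, replace $f$ by $(1-\tau)f+\tau g_i$ on each $Q_{a_i}$. This preserves properness, and by convexity it does not change the sets $Q_{a_i}$, so the cuts remain cuts. We obtain a concordance which retracts $Z_p$ onto $Y_p(J)$. It therefore suffices to show that $\|Z_\bullet\|\to D(\R^k\times J)$ is an equivalence on stalks.

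We first show that, near any $x\in X$, the element $s$ has a cut at any prescribed constant $a$. Let $W=Q_a\cap Q_x$. Identify $(a-\frac12,a+\frac12)$ with $\R$ by a homeomorphism which near $a$ is the translation taking $a$ to $0$. Ampleness then gives a map $g_x\colon W\to\R^k\times(a-\frac12,a+\frac12)$ whose germ at $(0,a)$ lifts to $\cO(\pt)$, and which equals $f$ outside a compact set $K$. Enlarge $K$ to contain $g_x^{-1}(0,a)$.

By (G2), $K$ has a product neighborhood $U\times V\subseteq Q_a$. Choose a compactly supported function $\mu\colon V\to[0,1]$ which is $1$ on an open set $V'\supseteq K$. Define $g$ on $Q_a|U$ by
\[
g(y,w)=\mu(w)g_x(w)+(1-\mu(w))f(y,w)\qquad\text{on }U\times V,
\]
and by $g=f$ elsewhere. Over $x$ it equals $g_x$. Under the proper map $(\pi,g)$, the complement of $U\times V'$ has closed image, and this image misses $(x,0,a)$. So after shrinking $U$, the preimage under $g$ of a small cube about $(0,a)$ lies in $U\times V'$. There $g(y,w)=g_x(w)$. Hence the germ of $(Q_a,g)$ at $(0,a)$ is the constant family on the germ of $(W,g_x)$, and it lifts to $\cO(U)$.

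Now the fiber over $s$ of the map of stalks at $x$ is $\|Z_\bullet^s\|$, where $Z^s_p$ is the space of admissible $(p+1)$-tuples of germs of cuts. It is non-empty, and is the increasing union of the subobjects defined by $a_p(x)<n$. Appending a fixed cut at the constant position $n+1$ gives a null-homotopy of the inclusion of the $n$th subobject. So $\|Z^s_\bullet\|$ is contractible.
\end{proof}

For a constant admissible sequence $a$, let $Y_p^a(J)\subseteq Y_p(J)$ be the part with positions $a$. This inclusion is a weak equivalence. To see it, choose homeomorphisms $h_{a'}$ of $J$, depending continuously on the admissible sequence $a'$, with $h_a=\mathrm{id}$ and $h_{a'}(a_i+t)=a_i'+t$ for $|t|\le\frac14$. They identify $Y_p(J)$ with the product of $Y_p^a(J)$ and the presheaf of admissible sequences, and the latter is contractible by convexity. The same applies to $N_p\cC_\cO$.

\begin{corollary}\label{cor:BC}
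If $\cO$ is an ample system in one variable, then $B\cC_\cO\simeq|D(\R)|$.
\end{corollary}

\begin{proof}
Take $k=0$ and $J=\R$. Restriction gives a semi-simplicial map $Y_\bullet(\R)\to N_\bullet\cC_\cO$. With the positions fixed, it is a directed colimit of the weak equivalences (D4). Now apply Proposition~\ref{prop:cut}.
\end{proof}

\subsection{Delooping}

Let $k\ge1$. For $o\in D^\circ_{k+1}(\pt)$, let $L(o)$ be the representing space of the fiber over $o$ of
\[
\colim_{\epsilon\to0}D\big(I_\epsilon^k\times[-\infty,\epsilon)\big)\longrightarrow D^\circ_{k+1}.
\]
Let $\Pi=I^k_\epsilon\times(b,b')$ be a box, and let $m\in D(\Pi)(\pt)$. For $z\in\Pi$, write $m_z$ for the germ of $m$ at $z$, and put $L_z=L(m_z)$.

A \emph{track} from $z$ to $z'$ is a germ, along a segment $\{0\}\times[0,\ell]\subseteq\R^k\times\R$, of a local diffeomorphism $\gamma$ into $\Pi$. We require that $\gamma$ be a translation near each end point, and that it take the end points to $z$ and $z'$. Gluing $\gamma^*m$ on the right, and then translating by $-\ell$, defines a map
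\[
\gamma_*\colon L_z\to L_{z'}.
\]
Concatenation of tracks corresponds to composition. By (D1), regularly homotopic tracks give homotopic maps; here $\ell$ is allowed to vary.

\begin{lemma}\label{lem:turn}
If $\gamma$ is a straight track along the axis $\{0\}\times\R$, then $\gamma_*$ is an equivalence.
\end{lemma}

\begin{proof}
The derivative of a track along its segment is a loop in $\GL_{k+1}(\R)$. Since $k\ge1$ and $\Pi$ is convex, the Smale--Hirsch theorem \cite{Smale,Hirsch} says that this gives a bijection from the regular homotopy classes of tracks from $z$ to $z'$ onto $\pi_1\GL_{k+1}(\R)$. Call a track \emph{untwisted} if its class is trivial. A straight track is untwisted, and there is an untwisted track in the opposite direction. Both concatenations of the two are closed and untwisted. So it suffices to show that $\gamma_*\simeq\mathrm{id}$ when $\gamma$ is a closed untwisted track at a point $z$ of the axis.

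Translate so that $z=0$. Let $\iota$ be a straight track in $\Pi$ from a point $(0,-c)$ to $0$. Choose a regular homotopy $h$ from the concatenation $\iota\cdot\gamma$ to $\iota$. For $0<r\le1$, put $\gamma^r(v)=r\gamma(v/r)$, and define $\iota^r$ and $h^r$ likewise. These lie in $r\Pi\subseteq\Pi$.

Let $L^r$ be the representing space of the fiber of
\[
D\big(I^k_{r\epsilon}\times[-\infty,rb')\big)\to D(r\Pi)
\]
over $m|r\Pi$. Then $L_0=\colim_{r\to0}L^r$. Write $j_r\colon L^r\to L_0$ for the canonical map. For $q\le r$, an element of $L^r$ is identified with $m$ along $\iota^q$. Therefore $j_r=\iota^q_*\circ\res$, where $\res$ restricts to the part to the left of $(0,-qc)$. Shrinking $\gamma$ to $\gamma^q$, and then using $h^q$, gives a homotopy
\[
\gamma_*j_r\simeq\gamma^q_*j_r=(\iota^q\cdot\gamma^q)_*\res\simeq\iota^q_*\res=j_r.
\]
This homotopy varies continuously with $q\in(0,r]$. For fixed $q$ it is compatible with the maps $L^r\to L^{r'}$, where $r\ge r'\ge q$. Write the mapping telescope of $L^1\to L^{1/2}\to L^{1/3}\to\cdots$ as the union of the cylinders $L^{1/n}\times[\frac1{n+1},\frac1n]$, and take $q$ to be the second coordinate. The homotopies then fit together to a homotopy from $\gamma_*$ to the identity of $L_0$.
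\end{proof}

\begin{proposition}\label{prop:deloop}
For $k\ge1$, the following square of restriction maps is cartesian:
\[
\xymatrix{
|D(\R^k\times[-\infty,\infty])|\ar[r]\ar[d]&|D(\R^k\times(-\infty,\infty])|\ar[d]\\
|D(\R^k\times[-\infty,\infty))|\ar[r]&|D(\R^k\times\R)|.}
\]
\end{proposition}

\begin{proof}
Take for $\cO$ the discrete system in $k+1$ variables. By Proposition~\ref{prop:cut}, we may replace each corner by $\|\,|Y_\bullet(J)|\,\|$ for the appropriate $J$.

In degree $p$ we may fix the positions $a_i$. By (D4) we may also pass to germs at $0$ in the $\R^k$ direction. Then (D2) splits an element at the positions $a_i$. Since $\cO$ is a constant presheaf of sets, we get
\[
|Y_p(J)|\simeq\coprod_{o_0,\dots,o_p}L_J(o_0)\times C_1(o_0,o_1)\times\dots\times C_p(o_{p-1},o_p)\times R_J(o_p).
\]
The factors represent the germs along $\{0\}\times(J\cap[-\infty,a_0])$, along $\{0\}\times[a_{i-1},a_i]$, and along $\{0\}\times(J\cap[a_p,\infty])$, with the indicated germs at the points $(0,a_i)$.

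If $-\infty\in J$, then $L_J(o)=L(o)$. If $-\infty\notin J$, then $L_J(o)$ is contractible, because by (D4) it is equivalent to the fiber over $o$ of the identity map of $D^\circ_{k+1}$.

Each horizontal map in the square is induced by removing $-\infty$ from $J$. In degree $p$ its fibers are therefore the spaces $L(o_0)$. The face maps $d_i$ with $i>0$ induce the identity on these fibers. The face map $d_0$ induces the map $L(o_0)\to L(o_1)$ which glues on a point of $C_1(o_0,o_1)$. Every component of $C_1(o_0,o_1)$ contains a point represented by some $m\in D(\Pi)(\pt)$, so this map is an equivalence by Lemma~\ref{lem:turn}.

By Lemma~\ref{lem:segal}, both horizontal maps have fiber $L(o_0)$ over a vertex with object $o_0$. The vertical maps induce the identity between these fibers. Every component of a realization contains a vertex, so the square is cartesian.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
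The one-point compactifications of the four spaces $\R^k\times J$ are homotopy equivalent to $S^k$, two points, and $S^{k+1}$. They form the pushout square which exhibits $S^{k+1}$ as the suspension of $S^k$. By (D3) and Proposition~\ref{prop:rho}, the map $\rho$ identifies the square of Proposition~\ref{prop:deloop} with the square obtained by applying $T$. Hence the structure map $T(\R^k)\to\Omega T(\R^{k+1})$ is an equivalence for $k\ge1$. The prespectrum $T(\R^k)$ presents $\MT(\cF)$, so
\[
|D(\R^k)|\simeq T(\R^k)\simeq\Omega^{\infty-k}\MT(\cF)\qquad\text{for all }k\ge1.
\]
Combine the case $k=1$ with Corollary~\ref{cor:BC}. All maps in the resulting zig-zag are natural for maps of geometries and of systems of objects.
\end{proof}

\begin{remark}
Axiom (G2) cannot be dropped. Let $\cF(Q/X)$ be a point if $\pi$ is locally injective, and empty otherwise. Then (G1) holds, the fibers are discrete sets, and $\MT(\cF)$ is the sphere spectrum. But $Q\mapsto Q\times(-\infty,0]$ is a concordance from the identity to the empty family. So $|D(\R)|$ is contractible, and the same holds for $B\cC_\cO$ with $\cO=D_1^\circ$.
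\end{remark}

\section{Tangential structures and local models}

\subsection{Two geometries}

We now set up the two cases of the introduction. In each, $\Str(E)$ denotes the space of tangential structures on the fibers of a submersion $\pi\colon E\to X$.

\emph{Topological manifolds.} Fix $\theta\colon B\to B\Top(d)$. Let $\cF(Q/X)$ be empty unless $\pi$ is a topological submersion whose fibers are $d$-manifolds. In that case let it be the space $\Str(Q)$ of lifts to $B$ of the classifying map of the vertical tangent microbundle.

\emph{Smooth $G$-manifolds.} As in \cite{GS}, fix a space $\Theta$ with commuting actions of $G$ and $\GL_d(\R)$. A point of $\cF(Q/X)$ consists of a smooth proper $G$-manifold $E$, an invariant submersion $E\to X$ with $d$-dimensional fibers, a homeomorphism $E/G\cong Q$ over $X$, and a point of $\Str(E)$. Here $\Str(E)$ is the space of $(G\times\GL_d(\R))$-maps from the vertical frame bundle to $\Theta$. Along $Q'/X'\to Q/X$, the manifold $E$ pulls back to $Q'\times_QE$.

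From now on a letter such as $W$ denotes the manifold itself. Its underlying locally compact space is $W/G$, with $G$ trivial in the topological case. For proper actions we use the existence of slices, of invariant metrics and of invariant partitions of unity \cite{Palais}. In both cases $\Str$ satisfies descent for invariant open covers, and $\Str(W)\simeq\Str(U\times W)$ for contractible $U$.

In both cases, let $\cO(X)$ be the space of bundles $M\to X$ of $(d-1)$-manifolds without boundary, with compact orbit space, together with a tangential structure on $M\times\R$. It maps to $D_1^\circ(X)$ by taking the germ of the projection $M\times\R\to\R$.

\begin{proposition}\label{prop:examples}
In both cases $\cF$ is a geometry, $\cO$ is ample, and $B\cC_\cO$ is the classifying space of the usual cobordism category $\cC_\theta^{\Top}$, respectively $\cC^G_\Theta$.
\end{proposition}

\begin{proof}
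Axiom (G1) is clear. By the homotopy invariance of $\Str$, we may ignore tangential structures in checking (G2) and ampleness.

In the topological case, (G2) is the union lemma: in a topological submersion whose fibers are manifolds, every compact subset of a fiber has a product neighborhood. This holds in every dimension \cite[6.15]{Siebenmann}, \cite[Essay~II, \S1]{KS}. Ampleness is a case of topological transversality: a proper map $W\to\R$ can be changed on a compact set so that, near its zero set $M$, it is the projection of a bicollar on the closed manifold $M$. This also holds in every dimension \cite[Essay~III, \S1]{KS}, \cite[\S9.5]{FQ}.

In the smooth case, choose an invariant connection for $E\to X$. Near a cocompact subset of $E_x$, parallel transport along short rays from $x$ is defined, and gives (G2). For ampleness, make $f$ smooth and invariant near its zero set, and use Sard's theorem to arrange that $0$ is a regular value. The normalized gradient flow for an invariant metric gives the bicollar.

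Let $N_p\cC(X)$ be the space of bundles over $X$ of cobordisms with tangential structure, divided into $p$ consecutive pieces, with germs of collars on the $p+1$ hypersurfaces. Its representing space is the disjoint union of the homotopy orbit spaces $\Str(W)_{h\mathrm{Aut}(W)}$. Here $W$ runs over such divided cobordisms, and $\mathrm{Aut}(W)$ consists of the automorphisms that preserve the pieces and are products near the hypersurfaces. This is the nerve of the usual cobordism category. The embedded models of \cite{GMTW,GLK,GS} are levelwise equivalent to it, because the spaces of embeddings used there are contractible.

Forgetting $f$ and the $a_i$ gives a semi-simplicial map $N_\bullet\cC_\cO\to N_\bullet\cC$. Indeed $f^{-1}[a_0,a_p]\to X$ is a bundle, by the union lemma or by Ehresmann's theorem. Over a given bundle, the choices of $(f,a_0,\dots,a_p)$ form a convex set, which is non-empty locally on $X$. So in each degree the target is stalkwise equivalent to the realization of the \v Cech nerve of this map. Each term of that \v Cech nerve retracts linearly onto its diagonal. Hence the map is a levelwise weak equivalence.
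\end{proof}

\subsection{Reduction to tubes}

A \emph{tube} is an object of $\cM$ whose manifold is $\R^d$ in the topological case, or some $G\times_HV$ in the smooth case. Let $\cB\subseteq\cM$ be the full subcategory of tubes. The tubes contained in $W$ give a basis for the topology of $W/G$. This space has covering dimension at most $d$.

\begin{lemma}\label{lem:local}
Let $W\in\cM$.
\begin{enumerate}[(i)]
\item For each tube $U$, the functor $W'\mapsto\cM(U,W')$ on invariant open subsets of $W$ is a cosheaf of spaces on $W/G$.
\item A map of cosheaves of spectra on $W/G$ which is an equivalence on a basis is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Emb_0(U,W)$ be the space of equivariant embeddings, ignoring tangential structures. Evaluation on the central orbit gives a map $\ev\colon\Emb_0(U,W)\to W/G$. By shrinking $U$ towards its central orbit, one sees that $\Emb_0(U,W')\to\ev^{-1}(W'/G)$ is a weak equivalence. The open subsets of any space form a cosheaf of spaces \cite{DI}, so $\Emb_0(U,-)$ is a cosheaf. Now $\cM(U,W')$ is a fiber of $\Emb_0(U,W')\to\Str(U)$, and taking fibers commutes with colimits. This proves (i).

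For (ii), let $A$ be the cofiber. For any spectrum $E$, the sheaf of spaces $\Map(A(-),E)$ has contractible stalks. On a paracompact space of finite covering dimension, such a sheaf is contractible \cite[7.2.1.12, 7.2.3.6]{HTT}. Thus $A=0$.
\end{proof}

\begin{proposition}\label{prop:tubes}
In both cases, $\MT(\cF)\simeq\colim_{U\in\cB}\Gamma_c(U/G)$.
\end{proposition}

\begin{proof}
It suffices to show that $W\mapsto\Gamma_c(W/G)$ is the left Kan extension of its restriction to $\cB$. The value of this Kan extension at $W$ is the coend of $\cM(U,W)_+\wedge\Gamma_c(U/G)$ over $U\in\cB$. By Lemma~\ref{lem:local}(i) it is a cosheaf on $W/G$. It maps to the cosheaf $\Gamma_c$ by an equivalence on tubes. Now apply Lemma~\ref{lem:local}(ii).
\end{proof}

\begin{proof}[Proof of the Main Theorem for topological manifolds]
By Kister's theorem \cite{Kister}, the inclusion of $\Top(d)$ in the space of self-embeddings of $\R^d$ is an equivalence, for every $d$. So $\cB$ is the $\infty$-groupoid $\Str(\R^d)_{h\Top(d)}\simeq B$. On it, $\Gamma_c$ is the fiberwise dual of the sphere bundle obtained by compactifying the $\R^d$-bundle $\theta$. Its colimit is by definition $\MT(\theta)$. The first claim now follows from the Main Theorem and Propositions~\ref{prop:examples} and~\ref{prop:tubes}.

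If $\theta$ is lifted to $BO(d)$, then forgetting smooth structures is a map of geometries, compatible with the systems of objects. On categories of tubes it induces the identity of $B$. The second claim follows by naturality.
\end{proof}

\section{Group actions}

\subsection{The orbit type filtration}

Write $\MT^G(\Theta)$ for the spectrum of the geometry of smooth $G$-manifolds. By the Main Theorem and Propositions~\ref{prop:examples} and~\ref{prop:tubes},
\[
B\cC^G_\Theta\simeq\Omega^{\infty-1}\MT^G(\Theta),\qquad \MT^G(\Theta)\simeq\colim_{G\times_HV\in\cB}\Gamma_c(V/H).
\]
For $\lambda=(H,V)$ put $U_\lambda=G\times_HV$ and $B_\lambda=\Str(U_\lambda)_{hA_\lambda}$. When $\Theta$ is a point, $B_\lambda=BA_\lambda$. So the next proposition completes the proof of the Main Theorem with group actions.

\begin{proposition}\label{prop:filtration}
There is a filtration $0=F_{d+1}\to\dots\to F_0=\MT^G(\Theta)$ in which $F_j/F_{j+1}$ is the sum of the Thom spectra $B_\lambda^{-V^H}$ over all $\lambda=(H,V)$ with $\dim V^H=j$.
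\end{proposition}

\begin{proof}
A point of $W$ has \emph{type} $\lambda$ if its orbit is the central orbit of a tube $U_\lambda\subseteq W$. Its \emph{index} is then $\dim V^H$. Let $W_\lambda$ be the set of points of type $\lambda$, and $W_{\ge j}$ the set of points of index at least $j$.

In $U_\lambda$, the points of $G\times_HV^H$ have type $\lambda$, and all other points have larger index. Indeed, if $v\in V$ has a non-zero component $v_1$ orthogonal to $V^H$, then $V^H\oplus\R v_1$ is fixed in the slice representation at $v$. Hence $W_{\ge j}$ is open. Also $W_{\ge j}-W_{\ge j+1}$ is the topological disjoint union of the $W_\lambda$ of index $j$.

Embeddings preserve types, so we may put $F_j=\colim_{W\in\cM}\Gamma_c(W_{\ge j}/G)$. By Lemma~\ref{lem:gammac},
\[
F_j/F_{j+1}\simeq\bigvee_{\lambda\text{ of index }j}\ \colim_{W\in\cM}\Gamma_c(W_\lambda/G).
\]

Let $\cB_\lambda\subseteq\cM$ be the full subcategory of tubes of type $\lambda$. We claim that $W\mapsto\Gamma_c(W_\lambda/G)$ is the left Kan extension of its restriction to $\cB_\lambda$. Neither this functor nor the Kan extension changes if $W$ is replaced by $W_{\ge j}$. Both are cosheaves on $W_{\ge j}/G$. They agree on tubes of type $\lambda$. Any other tube in $W_{\ge j}$ contains no point of type $\lambda$, so both vanish on it. The claim follows from Lemma~\ref{lem:local}(ii).

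A self-embedding of $U_\lambda$ takes the central orbit into $G\times_HV^H$. Translate it back along $V^H$, linearize, and orthonormalize. This shows that $\Emb_0(U_\lambda,U_\lambda)\simeq A_\lambda$, so that $\cB_\lambda\simeq B_\lambda$. On $\cB_\lambda$ our functor is $\Gamma_c(V^H)=S^{-V^H}$, and its colimit is $B_\lambda^{-V^H}$.
\end{proof}

For example, let $G=S^1$ and $d=1$. The tubes are the line with trivial action and the circles $S^1/C_n$. There are no embeddings between different types, so
\[
\MT^{S^1}(1)\simeq\MT O(1)\vee\bigvee_{n\ge1}\Sigma^\infty BS^1_+.
\]

\subsection{Failure of the fixed point formula}

Let $G$ be compact. The $G$-spectrum $\MT O_d$ of \cite{GS} assigns to a representation $V$ the Thom space of the orthogonal complement of the tautological bundle over the Grassmannian of $d$-planes in $V$.

Suppose given a closed $G$-manifold $M$, two $G$-vector bundles $\xi$ and $\eta$ over it with $\dim\xi=d$, and an equivariant isomorphism
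\begin{equation}\label{eq:cycle}
TM\oplus\R^b\cong\xi\oplus\eta\oplus\R^{n+b}.
\end{equation}
The collapse map, the zero section of $\eta$, and the classifying map of $\xi$ give a class
\[
[M,\xi,\eta]\colon\ S^n\to M^{-\xi-\eta}\to M^{-\xi}\to\MT O_d
\]
in $\pi_n^G\MT O_d$.

Let $n\ge0$. For the geometry of $G$-manifolds, $D(\R)$ is a sheaf on $\cX$. By \cite{BBP}, every element of $\pi_{n+1}B\cC_d^G=\pi_{n+1}|D(\R)|$ is therefore represented by a family $(E,f)$ over $S^{n+1}$ which is empty near the base point. We may take $f$ smooth near its zero set, with $0$ a regular value. The Pontrjagin--Thom map $\alpha$ sends this element to $[f^{-1}(0),T^\pi E,0]$, where $T^\pi E$ is the vertical tangent bundle.

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
Choose a circle in $G$, and let $H$ be its subgroup of order $2$. The normalizer of $H$ is its centralizer $Z$, and $K=Z/H$ has positive dimension. Write $\mathfrak g$, $\mathfrak z$, $\mathfrak k$ for the Lie algebras.

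The $H$-fixed points of $\MT O_d(V)$ split as a wedge, according to the dimension of the fixed part of the $d$-plane. Project to the summand where this dimension is zero, and then to $S^{V^H}$. This defines a homomorphism
\[
\chi\colon\pi_n^G\MT O_d\to\pi_n^K\Sph.
\]
Suppose that $\eta^H=0$ over $M^H$. Then $\chi[M,\xi,\eta]$ is the class of the $K$-manifold $M_0\subseteq M^H$ on which $\xi^H=0$, with the equivariant stable framing given by \eqref{eq:cycle}.

The tom Dieck splitting \cite[Ch.~V]{LMS} writes $\pi^K_n\Sph$ as the sum, over conjugacy classes of closed subgroups $L\le K$, of the $n$th homotopy groups of the Thom spectra of the adjoint bundles over $B(N_KL/L)$. A framed $K$-manifold all of whose stabilizers are conjugate to $L$ lies in the summand of $L$. Let
\[
\chi_1\colon\pi_n^G\MT O_d\to\pi_n(BK^{\mathfrak k})
\]
be the component of $\chi$ at the trivial subgroup.

We first show that $\chi_1\alpha=0$. Let $E_0\subseteq E^H$ be the union of the components on which $(T^\pi E)^H=0$. The $K$-invariant map $E_0\to S^{n+1}$ has discrete fibers. So the identity component of $K$ acts trivially on $E_0$, and hence on $M_0$. The class of $M_0$ therefore lies in summands with $\dim L>0$.

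It remains to find an element of infinite order in the image of $\chi_1$, for some $n$. We begin by checking that $\pi_*(BZ^{\mathfrak z})\otimes\R\ne0$. By the Thom isomorphism and Chern--Weil theory, its graded dual is the space of polynomials on $\mathfrak z$ that transform under $Z$ by the character $\det\mathrm{Ad}$. If this character is trivial, take a constant. Otherwise let $Z^+$ be its kernel, and let $v\in\mathfrak z$ generate a dense subgroup of a maximal torus. The stabilizer of $v$ centralizes that torus. It thus acts trivially on the Lie algebra of the torus and complex linearly on the root spaces, and so lies in $Z^+$. Hence the compact sets $Z^+v$ and $(Z-Z^+)v$ are disjoint. Take a polynomial which is positive on the first and negative on the second. Its average against $\det\mathrm{Ad}$ is non-zero, as required.

Choose a class of infinite order in some $\pi_n(BZ^{\mathfrak z})$. It is represented by a closed free $Z$-manifold $F$ with an equivariant stable framing. The map $BZ^{\mathfrak z}\to BK^{\mathfrak k}$ is a rational equivalence, so $[F/H]\in\pi_n(BK^{\mathfrak k})$ also has infinite order. Let $S$ be the one-point compactification of $\R^d$, with $H$ acting by $-1$. Since $H$ is central in $Z$, we can form
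\[
M=G\times_Z(F\times_HS).
\]
Let $\xi$ be the tangent bundle along $S$, and let $\eta$ be the bundle associated with $\mathfrak g/\mathfrak z$. The framing of $F$ gives an isomorphism \eqref{eq:cycle}.

The stabilizer of $[g,y]\in M$ is contained in $gHg^{-1}$. It follows that $M^H=F/H\times S^H$, which is two copies of $F/H$ with the same framing. On it, $\xi^H=0$ and $\eta^H=0$. Thus $\chi_1[M,\xi,\eta]=2[F/H]$ has infinite order, and no non-zero multiple of $[M,\xi,\eta]$ lies in the image of $\alpha$.
\end{proof}

\end{document}
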